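\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{Remark}{section}

\begin{document}

\title[Non-existence of conformally compact Einstein metrics]{On Non-existence of Conformally Compact Einstein Metrics with Prescribed Topology and Positive Conformal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every $n\geq 5$ there is an open set of conformal classes on $\mathbb{S}^n$, joined to the round class through classes of positive Yamabe constant, which bound no conformally compact Einstein (CCE) metric on the ball. More generally, in these dimensions no fixed manifold carries CCE metrics for all the classes in a component of the space of positive conformal classes on its boundary. The sphere examples can be taken homogeneous when $n=4k+3$: we give explicit ranges of $\mathrm{Sp}(k+1)$-invariant and $\mathrm{Spin}(9)$-invariant metrics which cannot be filled on the ball. The proofs rest on a sharp extension theorem. If the conformal infinity of a CCE manifold has a representative with scalar curvature at least $n(n-1)$, then every map $f$ from it to a unit sphere with $|df|^2+|\tau(f)|/\sqrt{n}\leq n$ extends to the interior as a map to that sphere, unless the manifold is the hyperbolic space. No symmetry, spin or sectional curvature assumption is made on the filling.
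\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the existence problem for conformally compact Einstein (CCE) metrics with prescribed conformal infinity (see Definition \ref{defn_CCE}). Let $B_1$ be the unit ball in $\mathbb{R}^{n+1}$, with boundary $\mathbb{S}^n$. We call a conformal class {\it positive} if it contains a metric of positive scalar curvature. The path component of the round class in the space of positive classes on $\mathbb{S}^n$ will be called the {\it round component}. Our main question is whether every class in the round component is the conformal infinity of a CCE metric on $B_1$.

Graham and Lee \cite{GL} proved that this is so for classes near the round one. The round class itself is filled only by the hyperbolic space, see \cite{AD}\cite{Q}\cite{DJ}\cite{LQS}. It is therefore natural to start from the hyperbolic metric and follow a path of positive classes. For $n=3$ this is the programme of Anderson \cite{Anderson1}\cite{Anderson2}. It has recently been taken up by Mazurowski, Wang, Yao and Zhou \cite{MWYZ} and by Loren \cite{Loren}, with applications to the Yamabe invariant of spherical space forms. In higher dimensions G. Li \cite{Li2} applied the continuity method to the $\mathrm{SU}(k+1)$-invariant metrics on $\mathbb{S}^{2k+1}$, for as long as the filling stays non-positively curved. Families of cohomogeneity one Einstein metrics with principal orbit $\mathbb{S}^{4k+3}$ were constructed by Chi \cite{Chi}.

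In the opposite direction, Witten and Yau \cite{WY} (see also \cite{CG}) showed that a positive conformal infinity is connected and that its fundamental group maps onto that of the filling. Gursky and Han \cite{GH} found positive classes on $\mathbb{S}^7$ which cannot be filled on the ball, and their index obstruction was developed in \cite{GHS} for spin fillings of dimension $4k$. This obstruction is constant on each component, so it says nothing about the round component. The spinorial argument of Hijazi and Montiel \cite{HM} rules out spin fillings of non-round manifolds carrying a real Killing spinor. It applies to one metric in the round component of $\mathbb{S}^7$, namely Jensen's Einstein metric, but only to such special Einstein metrics. We know of no earlier obstruction which applies to an open subset of the round component, or to that component in every large dimension.

We answer the question in the negative for all $n\geq5$. The failure is not special to the ball, or to the round component.

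\begin{thm}\label{thm_main}
Let $N$ be a closed connected manifold of dimension $n\geq5$, let $\hat{g}_0$ be a metric of positive scalar curvature on $N$, and let $k\geq1$ be an integer. Then there are a metric $\hat{g}_1$, joined to $\hat{g}_0$ by a path of metrics of positive scalar curvature, and a $C^2$ neighborhood $\mathcal{U}$ of $\hat{g}_1$ with the following property. Every CCE manifold $(M,g)$ with conformal infinity $(N,[\hat{g}])$, for a smooth metric $\hat{g}\in\mathcal{U}$, satisfies
\begin{align*}
\dim H_3(M;\mathbb{Z}_2)\geq k.
\end{align*}
Hence for any compact manifold $\overline{M}$ with boundary $N$, each component of the space of positive classes on $N$ contains a non-empty open set of classes which are not the conformal infinity of a CCE metric on $M$. In particular, the round component of $\mathbb{S}^n$ contains a non-empty open set of classes which cannot be filled on $B_1$.
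\end{thm}

So in these dimensions the continuity method cannot reach a whole component, whatever the topology of the filling. When $n=4k+3$ the obstruction is already visible among homogeneous metrics. Let $\pi:\mathbb{S}^{4k+3}\to\mathbb{H}P^k$, $k\geq 1$, be the Hopf fibration, and write the round metric as $\sigma_1^2+\sigma_2^2+\sigma_3^2+g_H$, where $\sigma_i$ are the components of the standard connection form and $g_H$ is the horizontal part. Up to scaling and isometry, the $\mathrm{Sp}(k+1)$-invariant metrics are
\begin{align}\label{eqn_Spmetric}
\hat{g}=t_1\sigma_1^2+t_2\sigma_2^2+t_3\sigma_3^2+g_H,\qquad t_i>0,
\end{align}
see \cite{Ziller}. Similarly, the $\mathrm{Spin}(9)$-invariant metrics on $\mathbb{S}^{15}$ are obtained from the round one by multiplying it by $t>0$ along the fibers of $\mathbb{S}^{15}\to\mathbb{S}^8$.

\begin{thm}\label{thm_homogeneous}
Let $(M,g)$ be a CCE manifold with conformal infinity $(\mathbb{S}^n,[\hat{g}])$.
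\begin{enumerate}
\item Suppose that $n=4k+3$, $k\geq1$, and that $\hat{g}$ has the form $(\ref{eqn_Spmetric})$ with
\begin{align}\label{ineqn_Sp}
\frac{2(t_1t_2+t_1t_3+t_2t_3)-t_1^2-t_2^2-t_3^2}{t_1t_2t_3}-2k(t_1+t_2+t_3)>24k^2.
\end{align}
Then $H^{4j}(M;\mathbb{Z}_2)\neq0$ for $1\leq j\leq k$.
\item Suppose that $n=15$ and that $\hat{g}$ is $\mathrm{Spin}(9)$-invariant with $t<\frac{\sqrt{19}-4}{2}$. Then $H^8(M;\mathbb{Z}_2)\neq0$.
\end{enumerate}
The same conclusions hold for all smooth metrics $C^2$ close enough to $\hat{g}$. In particular, none of these classes can be filled on $B_1$.
\end{thm}

For $t_1=t_2=t_3=t$, condition $(\ref{ineqn_Sp})$ reads $t^{-1}-2kt>8k^2$. On $\mathbb{S}^7$ this is $t<\frac{3\sqrt2-4}{2}=0.121\ldots$, while Jensen's metric has $t=\frac15$. These metrics, and those in (2), lie in the round component, since the scalar curvature is positive for all $0<t\leq 1$.

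Our approach loosely resembles the scheme of \cite{Li1} and \cite{Li2}. There, a structure given at conformal infinity is first extended to the interior. The extension has a distinguished point, the center of gravity, and the geometry at this point is compared with the boundary data by monotonicity arguments which use suitable integrating factors. In those papers the structure is a transitive group action, and extending it requires non-positive curvature. Without such a hypothesis Killing fields need not extend, see Delay \cite{Delay}, so the resulting ODEs cannot exclude arbitrary fillings. We extend a {\it map} from the boundary to a sphere instead of a group action. The extension takes values in the Euclidean ball and needs no curvature hypothesis. If the map does not extend as a map to the sphere, then its extension has a zero. A maximum principle shows that such a point cannot exist when the map varies slowly on the scale of the scalar curvature.

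For a smooth map $f$ from $(\partial M,\hat{g})$ to the unit sphere $\mathbb{S}^m\subset\mathbb{R}^{m+1}$, denote by $\tau(f)=\Delta_{\hat{g}}f+|df|^2f$ its tension field. Thus $\tau(f)=0$ if and only if $f$ is a harmonic map.

\begin{thm}\label{thm_extension}
Let $(M^{n+1},g)$, $n\geq3$, be a CCE manifold, and let $\hat{g}$ be a representative of its conformal infinity with scalar curvature $R_{\hat{g}}\geq n(n-1)$. Let $f:\partial M\to\mathbb{S}^m$, $m\geq0$, be a smooth map with
\begin{align}\label{ineqn_hyp}
|df|^2+\frac{1}{\sqrt{n}}|\tau(f)|\leq n.
\end{align}
Then either $f$ extends to a continuous map $\overline{M}\to\mathbb{S}^m$, or $(M,g)$ is the hyperbolic space.
\end{thm}

For $m=0$ the theorem says that a positive conformal infinity is connected, so it can be viewed as a higher dimensional version of the Witten--Yau theorem. For the identity map of the round sphere, which does not extend, it gives a short proof of the rigidity of the hyperbolic space. The number $n$ on the right of $(\ref{ineqn_hyp})$ is optimal, as the identity map and the non-hyperbolic metrics of \cite{GL} show. The inequality is analogous to the one in Llarull's theorem \cite{Llarull}, but the proof uses no spinors.

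Several ingredients of the proof come from earlier work. The eigenfunction $v$ with $\Delta v=(n+1)v$, and the superharmonicity of $v^2-|\nabla v|^2$, are due to Lee \cite{Lee1} and were used for rigidity by Qing \cite{Q}. Extending a map by averaging, and controlling the distance of the average from the target by the oscillation, is familiar from Douady and Earle \cite{DE} and from Brezis and Nirenberg \cite{BN}. What we add is a sharp gradient estimate for the extension, and a sharp bound on its distance from the target.

Theorem \ref{thm_extension} also applies to products, including those of dimension three.

\begin{thm}\label{thm_products}
Let $n\geq3$, and let $\mathbb{S}^m(r)$ denote the round sphere of radius $r$.
\begin{enumerate}
\item Let $(Z,h)$ be a closed connected manifold of dimension $n-m$, $m\geq 1$, which is not the boundary of any compact manifold. If $r^2\min R_h\geq m(n-m)>0$, then $Z\times\mathbb{S}^m(r)$ is not the conformal infinity of any CCE manifold. If the inequality is strict, the same holds for all $C^2$ nearby smooth metrics.
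\item If $r\geq(n-2)^{-\frac12}$, then every CCE manifold with conformal infinity $\mathbb{S}^1(r)\times\mathbb{S}^{n-1}(1)$ has constant sectional curvature $-1$.
\end{enumerate}
\end{thm}

For example, $\mathbb{R}P^2\times\mathbb{S}^1(r)$, with $\mathbb{R}P^2$ of curvature $1$, has no filling of any topology when $r\geq1$. It is filled by a quotient of the AdS--Schwarzschild metric when $r\leq3^{-1/2}$. Part (2) was proved by Chang, Yang and Zhang \cite{CYZ} for sufficiently long circles; the point here is the explicit threshold. Some threshold is needed, because AdS--Schwarzschild fillings exist for $r\leq(n(n-2))^{-1/2}$, see \cite{HP}\cite{Anderson2}.

We point out what is not proved. We do not decide whether the round component of $\mathbb{S}^4$ can be filled on the ball, since our construction needs two linked spheres of dimension at least two. Theorems \ref{thm_main} and \ref{thm_homogeneous} do not exclude fillings with enough homology. We do not claim that the explicit ranges in Theorems \ref{thm_homogeneous} and \ref{thm_products} are optimal.

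In Section \ref{section2} we collect the results that we quote. In Section \ref{section3} we construct the extension of a boundary map, prove the gradient estimate in Lemma \ref{lem_gradient} and the distance estimate in Lemma \ref{lem_variance}, and deduce Theorem \ref{thm_extension}. In Section \ref{section4} we apply these estimates to the Hopf fibrations and to products, which gives Theorems \ref{thm_homogeneous} and \ref{thm_products}. In Section \ref{section5} we deform an arbitrary metric of positive scalar curvature so that it contains linked families of relatively small spheres. These spheres must bound disjoint submanifolds in every filling, and this proves Theorem \ref{thm_main}.

\section{Preliminaries}\label{section2}

\begin{defn}\label{defn_CCE}
Let $M$ be the interior of a smooth compact connected manifold $\overline{M}$ of dimension $n+1\geq4$ with non-empty boundary. Let $x$ be a smooth function on $\overline{M}$ which is positive in $M$ and vanishes to exactly first order on $\partial M$. A smooth metric $g$ on $M$ is a conformally compact Einstein (CCE) metric if $x^2g$ extends to a $C^2$ metric on $\overline{M}$ and
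\begin{align}\label{eqn_Einstein}
Ric_g=-ng.
\end{align}
The conformal class of the restriction of $x^2g$ to $T\partial M$ is the conformal infinity of $g$, and $(M,g)$ is called a filling of this class. We always assume that the conformal infinity contains a smooth metric, and we only use smooth representatives.
\end{defn}

We need the first terms of the expansion of $g$ at infinity. They are given by the regularity theorem of Chru\'sciel, Delay, Lee and Skinner \cite{CDLS} together with the computation in \cite{Graham}.

\begin{thm}\label{thm_expansion}
Let $(M^{n+1},g)$ be a CCE manifold and let $\hat{g}$ be a representative of its conformal infinity. There is an identification of a neighborhood of $\partial M$ with $[0,\epsilon)\times\partial M$, of class $C^1$ up to the boundary and equal to the identity there, in which
\begin{align}\label{eqn_expansion}
g=x^{-2}(dx^2+g_x),\qquad g_x=\hat{g}+x^2g^{(2)}+O(x^3).
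\end{align}
Here $g^{(2)}$ is smooth, $\mathrm{tr}_{\hat{g}}g^{(2)}=-J$ with $J=\frac{R_{\hat{g}}}{2(n-1)}$, and the remainder is still $O(x^3)$ after any number of applications of $x\partial_x$ and of derivatives along $\partial M$.
\end{thm}

The next result is a special case of Chernysh's refinement \cite{Chernysh} of the surgery theorem of Gromov and Lawson \cite{GrL}. A detailed proof is in \cite{EF}.

\begin{thm}\label{thm_isotopy}
Let $N$ be a closed manifold of dimension $n\geq5$, and let $\mathbb{S}^2\times D^{n-2}\subset N$ be an embedded tube. Every metric of positive scalar curvature on $N$ can be joined, through such metrics, to one which on the tube is the product of the unit sphere $\mathbb{S}^2$ with a rotationally symmetric metric on $D^{n-2}$, the latter being a round cylinder near $\partial D^{n-2}$.
\end{thm}

The following pinching theorem will be used only for Theorem \ref{thm_products} (2). We write $Y$ for the Yamabe constant.

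\begin{thm}\label{thm_pinching} {\rm (\cite{LQS}, Theorem 1.6)}
For $n\geq3$ and $\epsilon>0$ there is $\delta>0$ such that the sectional curvatures of any CCE manifold $(M^{n+1},g)$ with $Y(\partial M,[\hat{g}])\geq(1-\delta)Y(\mathbb{S}^n)$ lie in $[-1-\epsilon,-1+\epsilon]$.
\end{thm}

Our convention is $\Delta=\mathrm{tr}\nabla^2$. The symbols $\nabla$ and $\Delta$ without subscript refer to $g$, and norms of quantities on the boundary refer to $\hat{g}$. For a closed $n$-manifold with a metric $\hat{g}$ of positive scalar curvature and a smooth map $f$ from it to $\mathbb{S}^m$, we set
\begin{align}\label{eqn_Theta}
\Theta(\hat{g},f)=\frac{n-1}{\min R_{\hat{g}}}\,\max\Big(|df|^2+\frac{1}{\sqrt{n}}|\tau(f)|\Big).
\end{align}
This number does not change when $\hat{g}$ is multiplied by a constant, and it is continuous in $\hat{g}$ for the $C^2$ topology. The hypotheses of Theorem \ref{thm_extension} imply $\Theta\leq1$. Conversely, if $\Theta\leq 1$, then they hold after $\hat{g}$ is scaled so that $\min R_{\hat{g}}=n(n-1)$. Since $-|df|^2f$ and $\tau(f)$ are the normal and tangential parts of $\Delta_{\hat{g}}f$, we also have
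\begin{align}\label{ineqn_Theta}
\Theta(\hat{g},f)\leq\frac{2(n-1)}{\min R_{\hat{g}}}\max|\Delta_{\hat{g}}f|.
\end{align}

\section{Extension of Maps from a Positive Conformal Infinity}\label{section3}

In this section $(M^{n+1},g)$ is a CCE manifold, $\hat{g}$ is a representative of its conformal infinity, and $x$ is as in Theorem \ref{thm_expansion}. We begin with Lee's eigenfunctions, allowing arbitrary vector-valued boundary data.

\begin{lem}\label{lem_eigenfunction}
For each smooth $\phi:\partial M\to\mathbb{R}^l$ there is a unique smooth $w=w_\phi:M\to\mathbb{R}^l$ such that $\Delta w=(n+1)w$ and, near $\partial M$,
\begin{align}\label{eqn_wexpansion}
w=\frac{\phi}{x}+\frac{\Delta_{\hat{g}}\phi+J\phi}{2n}\,x+z,\qquad|z|+|\nabla z|_g=O(x^2).
\end{align}
It depends linearly on $\phi$.
\end{lem}
\begin{proof}
By $(\ref{eqn_expansion})$, near the boundary
\begin{align*}
\Delta=(x\partial_x)^2-\big(n+Jx^2+O(x^3)\big)\,x\partial_x+x^2\Delta_{g_x}.
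\end{align*}
Hence for smooth $\phi$ and $\psi$ on $\partial M$,
\begin{align*}
(\Delta-n-1)\Big(\frac{\phi}{x}+\psi x\Big)=(\Delta_{\hat{g}}\phi+J\phi-2n\psi)\,x+O(x^2).
\end{align*}
Take $\psi=\frac{1}{2n}(\Delta_{\hat{g}}\phi+J\phi)$, and let $w_0$ be a smooth function on $M$ equal to $\frac{\phi}{x}+\psi x$ near $\partial M$. Then $h=(\Delta-n-1)w_0$ is $O(x^2)$.

We have $(\Delta-n-1)x^2=(3-3n+O(x^2))x^2\leq-x^2$ for $x\leq\epsilon_1$, if $\epsilon_1$ is small. Let $b=x^2$ where $x\leq\epsilon_1$, and $b=\epsilon_1^2$ elsewhere. Then $(\Delta-n-1)b\leq-b$ weakly on $M$, and $|h|\leq Cb$. Solve $(\Delta-n-1)z=-h$ with zero boundary values on an exhaustion of $M$. By the maximum principle each component of the solutions is bounded by $Cb$, so a subsequence converges to a solution $z=O(x^2)$ on $M$. Interior estimates on balls of a fixed radius give $|\nabla z|_g=O(x^2)$. Then $w=w_0+z$ is the required function. The difference of two solutions tends to zero at $\partial M$, and so vanishes by the maximum principle. Linearity follows from uniqueness.
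\end{proof}

For $w:M\to\mathbb{R}^l$ denote $Q(w)=|w|^2-|\nabla w|^2$. This is the monotone quantity of our argument.

\begin{lem}\label{lem_Q}
Let $w=w_\phi$. Then
\begin{align}\label{eqn_Bochner}
\Delta Q(w)=-2|\nabla^2w-wg|^2,
\end{align}
and $Q(w)$ extends continuously to $\overline{M}$ with boundary value
\begin{align}\label{eqn_Qboundary}
B(\phi)=\frac{R_{\hat{g}}}{n(n-1)}|\phi|^2+\frac{2}{n}\,\phi\cdot\Delta_{\hat{g}}\phi-|d\phi|^2.
\end{align}
Consequently $Q(w)\geq\min_{\partial M}B(\phi)$ on $M$.
\end{lem}
\begin{proof}
By the Bochner formula and $(\ref{eqn_Einstein})$,
\begin{align*}
\tfrac12\Delta|\nabla w|^2=|\nabla^2w|^2+|\nabla w|^2,\qquad\tfrac12\Delta|w|^2=(n+1)|w|^2+|\nabla w|^2.
\end{align*}
Since $|\nabla^2w-wg|^2=|\nabla^2w|^2-(n+1)|w|^2$, we obtain $(\ref{eqn_Bochner})$. With $\psi$ as in the previous proof, $(\ref{eqn_wexpansion})$ gives
\begin{align}
&|w|^2=x^{-2}|\phi|^2+2\phi\cdot\psi+O(x),\label{eqn_wsquare}\\
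&|\nabla w|^2=x^{-2}|\phi|^2-2\phi\cdot\psi+|d\phi|^2+O(x).\notag
\end{align}
So $Q(w)=4\phi\cdot\psi-|d\phi|^2+O(x)$, which gives $(\ref{eqn_Qboundary})$. The last statement is the minimum principle.
\end{proof}

For the rest of this section, let $R_{\hat{g}}>0$, and let $f:\partial M\to\mathbb{S}^m$ be a smooth map with
\begin{align*}
\theta:=\Theta(\hat{g},f)\leq1.
\end{align*}
We scale $\hat{g}$ so that $\min R_{\hat{g}}=n(n-1)$. Then, with $e=\frac1n|df|^2$ and $\tau=\tau(f)$,
\begin{align}\label{ineqn_etau}
e+n^{-\frac32}|\tau|\leq\theta.
\end{align}

Let $v$ be the function $w_\phi$ for $\phi\equiv1$. Lemma \ref{lem_Q} gives
\begin{align}\label{ineqn_v}
v^2-|\nabla v|^2\geq1.
\end{align}
As $M$ is connected and $v>0$ near $\partial M$, it follows that $v\geq1$. We define the extension of $f$ by
\begin{align*}
F=\frac{w_f}{v}:M\to\mathbb{R}^{m+1}.
\end{align*}
It is continuous on $\overline{M}$ and equals $f$ on $\partial M$. With the integrating factor $v^2$, define
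\begin{align*}
\mathcal{L}u=v^{-2}\,\mathrm{div}(v^2\nabla u)=v^{-1}(\Delta-n-1)(vu).
\end{align*}
Then $\mathcal{L}F=0$. By the maximum principle, applied to linear functions of $F$,
\begin{align}\label{eqn_hull}
F(\overline{M})\ \text{ lies in the convex hull of }\ f(\partial M).
\end{align}
In particular the function
\begin{align*}
V=1-|F|^2
\end{align*}
is non-negative. It satisfies $\mathcal{L}V=-2|\nabla F|^2$.

\begin{lem}\label{lem_gradient}
On $M$ we have $v^2|\nabla F|^2\leq\theta\,(n+V)$.
\end{lem}
\begin{proof}
Fix $p\in M$, and let $a=F(p)$. By linearity, $w_{f-a}=v(F-a)$. This function vanishes at $p$, and so $Q(w_{f-a})(p)=-v^2|\nabla F|^2(p)$. Lemma \ref{lem_Q} then gives
\begin{align}\label{ineqn_pointwise}
v^2|\nabla F|^2(p)\leq\max_{\partial M}\big(-B(f-a)\big).
\end{align}
We have $\Delta_{\hat{g}}f=\tau-nef$ and $2(f-a)\cdot f=|f-a|^2+V(p)$. Using $R_{\hat{g}}\geq n(n-1)$, we obtain
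\begin{align*}
-B(f-a)\leq ne+e\big(|f-a|^2+V(p)\big)+\frac2n|\tau||f-a|-|f-a|^2.
\end{align*}
By $(\ref{ineqn_etau})$,
\begin{align*}
\frac2n|\tau||f-a|\leq2\sqrt{n}\,(\theta-e)|f-a|\leq(\theta-e)\big(n+|f-a|^2\big).
\end{align*}
Therefore
\begin{align*}
-B(f-a)\leq n\theta+eV(p)-(1-\theta)|f-a|^2\leq\theta\,(n+V(p)),
\end{align*}
and the lemma follows from $(\ref{ineqn_pointwise})$.
\end{proof}

\begin{lem}\label{lem_variance}
On $M$ we have
\begin{align}\label{ineqn_variance}
1-|F|^2\leq\frac{\theta}{v^2}\leq\theta.
\end{align}
Moreover, for each $p\in\overline{M}$ there is $y\in\partial M$ with $|F(p)-f(y)|^2\leq\theta$.
\end{lem}
\begin{proof}
By $(\ref{eqn_wsquare})$, the function $v^2V=v^2-|w_f|^2$ extends continuously to $\overline{M}$, with boundary value $-\frac1nf\cdot\Delta_{\hat{g}}f=e\leq\theta$. Let $c$ be its maximum, and suppose that $c>\theta$. Then $c$ is attained at a point $p\in M$. The function $U=V-cv^{-2}$ is non-positive and vanishes at $p$, and hence $\mathcal{L}U(p)\leq0$.

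On the other hand, by $(\ref{ineqn_v})$,
\begin{align*}
\mathcal{L}(v^{-2})=-2(n+1)v^{-2}+2v^{-4}|\nabla v|^2\leq-2v^{-2}(n+v^{-2}).
\end{align*}
Combining this with Lemma \ref{lem_gradient} and $V(p)=cv^{-2}(p)$, we have at $p$
\begin{align*}
\mathcal{L}U&\geq-2\theta v^{-2}(n+cv^{-2})+2cv^{-2}(n+v^{-2})\\
&=2v^{-2}\big[\,n(c-\theta)+c(1-\theta)v^{-2}\,\big]>0.
\end{align*}
This contradiction proves $(\ref{ineqn_variance})$.

For the last statement let $p\in M$ and $a=F(p)$. The function $1-2a\cdot F+|a|^2$ is annihilated by $\mathcal{L}$. Its boundary value is $|f-a|^2$, and its value at $p$ is $V(p)$. By the minimum principle, $\min_{\partial M}|f-a|^2\leq V(p)\leq\theta$. For $p\in\partial M$ take $y=p$.
\end{proof}

\begin{Remark}
On the hyperbolic space, with $f$ the identity map of the round sphere, one has $\theta=1$, $v=\cosh r$ and $|F|=\tanh r$ in polar coordinates. Equality holds everywhere in Lemma \ref{lem_gradient} and in the first inequality of $(\ref{ineqn_variance})$.
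\end{Remark}

\begin{proof}[Proof of Theorem \ref{thm_extension}]
We have $\theta\leq1$. If $F$ has no zero, then $F/|F|$ is the required extension. Otherwise, let $p_0\in M$ be a zero of $F$. By $(\ref{ineqn_variance})$, $v(p_0)=1$. Then $(\ref{ineqn_v})$ shows that $\nabla v(p_0)=0$ and that the superharmonic function $Q(v)$ attains its minimum $1$ at $p_0$. So $Q(v)$ is constant, and $\nabla^2v=vg$ by $(\ref{eqn_Bochner})$. A complete manifold which carries a positive solution of this equation with a critical point is isometric to the hyperbolic space, by Tashiro's theorem \cite{Tashiro}.
\end{proof}

\section{Non-existence of Conformally Compact Einstein Metrics with Homogeneous or Product Conformal Infinity}\label{section4}

We now apply the estimates to the Hopf fibrations. As these are not null-homotopic, they cannot extend to a ball.

\begin{proof}[Proof of Theorem \ref{thm_homogeneous}]
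(1) View $\mathbb{S}^{4k+3}$ as the set of unit column vectors $\xi\in\mathbb{H}^{k+1}$. Give the space of quaternionic Hermitian matrices the inner product $\mathrm{Re}\,\mathrm{tr}(A_1A_2)$, and define
\begin{align*}
f(\xi)=\sqrt{\frac{k+1}{k}}\Big(\xi\xi^*-\frac{1}{k+1}I\Big).
\end{align*}
Then $|f|=1$, and $f$ factors through $\pi$. Its components are restrictions of homogeneous harmonic polynomials of degree two, so they are eigenfunctions of the round metric with eigenvalue $8(k+1)$. For functions which are constant on the fibers of $\pi$, the gradient with respect to $(\ref{eqn_Spmetric})$ is the same as for the round metric. The two volume forms differ by a constant factor. Hence $\Delta_{\hat{g}}f=-8(k+1)f$, that is, $\tau(f)=0$ and $|df|^2=8(k+1)$.

The scalar curvature of $(\ref{eqn_Spmetric})$ is (see \cite{Ziller})
\begin{align*}
R_{\hat{g}}=16k(k+2)+2\,\frac{2(t_1t_2+t_1t_3+t_2t_3)-t_1^2-t_2^2-t_3^2}{t_1t_2t_3}-4k(t_1+t_2+t_3).
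\end{align*}
So $(\ref{ineqn_Sp})$ is equivalent to $R_{\hat{g}}>16k(4k+2)$, and it gives
\begin{align}\label{ineqn_thetaHopf}
\Theta(\hat{g},f)=\frac{8(k+1)(4k+2)}{R_{\hat{g}}}<\frac{k+1}{2k}\leq1.
\end{align}
From now on we use only the bound $\Theta(\hat{g},f)<\frac{k+1}{2k}$, which persists for $C^2$ nearby metrics.

Let $F$ be the extension of $f$ from Section \ref{section3}. By $(\ref{eqn_hull})$,
\begin{align*}
F=\sqrt{\frac{k+1}{k}}\Big(A-\frac{1}{k+1}I\Big),
\end{align*}
where $A$ is a continuous function on $\overline{M}$ whose values are non-negative Hermitian matrices of trace one. Since $1-|F|^2=\frac{k+1}{k}(1-\mathrm{tr}A^2)$, Lemma \ref{lem_variance} gives $\mathrm{tr}A^2>\frac12$. The largest eigenvalue of $A$ is at least $\mathrm{tr}A^2$. It is therefore larger than $\frac12$, and so it is simple. The corresponding quaternionic eigenline defines a continuous map $\overline{M}\to\mathbb{H}P^k$. On $\partial M$ we have $A=\xi\xi^*$, so this map extends $\pi$.

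Let $X$ be the closed manifold obtained by gluing a ball to $\overline{M}$ along $\mathbb{S}^{4k+3}$. The space $\mathbb{H}P^{k+1}$ is obtained from $\mathbb{H}P^k$ by attaching a ball along $\pi$. So our map extends to a map $X\to\mathbb{H}P^{k+1}$ of degree one modulo $2$. If $u\in H^4(X;\mathbb{Z}_2)$ is the pull-back of the generator, then $u^{k+1}\neq0$. Thus $u^j\neq0$ in $H^{4j}(X;\mathbb{Z}_2)\cong H^{4j}(M;\mathbb{Z}_2)$ for $1\leq j\leq k$.

(2) Let $f:\mathbb{S}^{15}\to\mathbb{S}^8$ be the Hopf map, with values in the unit sphere. Its components are again harmonic quadratic polynomials, and as above $\Delta_{\hat{g}}f=-32f$. The scalar curvature is $R_{\hat{g}}=224+42t^{-1}-56t$. The condition on $t$ is equivalent to $4t^2+16t-3<0$, that is, to $R_{\hat{g}}>448$. So $\Theta(\hat{g},f)=14\cdot32/R_{\hat{g}}<1$, and the bound $\Theta<1$ persists for nearby metrics. By Lemma \ref{lem_variance}, $F/|F|$ extends $f$ to $\overline{M}$. We conclude as in (1), with the octonionic projective plane in place of $\mathbb{H}P^{k+1}$.
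\end{proof}

\begin{Remark}
A filling of a positive class on $\mathbb{S}^n$ is simply connected by \cite{WY}. If it is non-positively curved, it is therefore contractible. So the classes in Theorem \ref{thm_homogeneous} have no non-positively curved filling at all, and the continuity method of \cite{Li2} cannot reach them.
\end{Remark}

\begin{proof}[Proof of Theorem \ref{thm_products}]
In both parts the conformal infinity is not a sphere, so $(M,g)$ is not the hyperbolic space. By Theorem \ref{thm_extension}, every map $f$ with $\Theta\leq1$ then extends.

(1) Let $f$ be the projection onto $\mathbb{S}^m(r)$, divided by $r$. It is harmonic, with $|df|^2=mr^{-2}$. So for the product metric $\hat{g}$,
\begin{align*}
\Theta(\hat{g},f)=\frac{m(n-1)}{r^2\min R_h+m(m-1)}\leq1.
\end{align*}
If $(M,g)$ is a filling, then $f$ extends to $\overline{M}$, and we may take the extension smooth. The preimage of a regular value is a compact manifold with boundary $Z$, contrary to the assumption. If the inequality is strict, then $\Theta<1$ also for nearby metrics.

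(2) Let $f$ be the projection onto $\mathbb{S}^1(r)$, divided by $r$. Then $\Theta=\frac{1}{(n-2)r^2}\leq1$, and so $f$ extends to a map $\overline{M}\to\mathbb{S}^1$. Pull back the $j$-fold covering of $\mathbb{S}^1$ by this map. We obtain a connected covering of $(M,g)$ which is CCE with conformal infinity $\mathbb{S}^1(jr)\times\mathbb{S}^{n-1}(1)$. The Yamabe constant of this product tends to $Y(\mathbb{S}^n)$ as $j\to\infty$, see \cite{Kobayashi}\cite{Schoen}. By Theorem \ref{thm_pinching}, the sectional curvatures of $g$ lie in $[-1-\epsilon,-1+\epsilon]$ for every $\epsilon>0$.
\end{proof}

\section{Non-existence of Conformally Compact Einstein Metrics of Given Topology in Each Component of Positive Conformal Classes}\label{section5}

In Section \ref{section4} a single fibration with small fibers was enough. In general we use several partial fibrations, whose fibers are linked. Throughout this section $n\geq5$ and $q=n-3\geq2$, and $N$, $\hat{g}_0$ and $k$ are as in Theorem \ref{thm_main}.

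Choose a tube $\mathbb{S}^2\times D^{q+1}$ inside a coordinate ball of $N$. By Theorem \ref{thm_isotopy}, we may assume that $\hat{g}_0$ is a product on the tube, and that near the boundary of the tube it is a cylinder over $\mathbb{S}^2(1)\times\mathbb{S}^q(\delta)$ for some $\delta>0$. Lengthening the cylinder does not change the minimum of the scalar curvature. So for every large $L$, the metric $\hat{g}_0$ is joined through metrics of positive scalar curvature to a metric which equals
\begin{align*}
L^2ds^2+g_{\mathbb{S}^2}+\delta^2g_{\mathbb{S}^q}\qquad\text{on}\quad\mathcal{C}=[0,1]\times\mathbb{S}^2\times\mathbb{S}^q,
\end{align*}
and has the same lower bound of the scalar curvature. Here $s$ increases away from the core $\mathbb{S}^2\times\{0\}$ of the tube.

Fix disjoint closed intervals in $(0,1)$, arranged from left to right in the order
\begin{align}\label{eqn_order}
I_1',\ I_1,\ I_2',\ I_2,\ \dots,\ I_k',\ I_k.
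\end{align}
Fix smooth functions $\alpha,\beta:[0,1]\to[0,1]$ with disjoint supports contained in $(0,1)$, such that $\alpha=1$ on each $I_i$ and $\beta=1$ on each $I_j'$. For $H\geq1$, let $\hat{g}_{H,L}$ be the metric obtained by replacing the cylinder with
\begin{align*}
L^2ds^2+a(s)^2g_{\mathbb{S}^2}+b(s)^2g_{\mathbb{S}^q},\qquad a=1+(H-1)\alpha,\quad b=\delta\big(1+(H-1)\beta\big).
\end{align*}

\begin{lem}\label{lem_psc}
Let $c_0=\min\{1,\delta^{-2},\min R_{\hat{g}_0}\}$. For each $H\geq1$ there is $L(H)$ such that the metrics $\hat{g}_{H',L}$ with $1\leq H'\leq H$ and $L\geq L(H)$ have scalar curvature at least $c_0$. In particular $\hat{g}_{H,L}$ is joined to $\hat{g}_0$ through metrics of positive scalar curvature.
\end{lem}
\begin{proof}
Off $\mathcal{C}$ there is nothing to prove. On $\mathcal{C}$ the scalar curvature is
\begin{align*}
\frac{2}{a^2}+\frac{q(q-1)}{b^2}-\frac{1}{L^2}\Big[\frac{4a''}{a}+\frac{2qb''}{b}+\frac{2(a')^2}{a^2}+\frac{q(q-1)(b')^2}{b^2}+\frac{4qa'b'}{ab}\Big].
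\end{align*}
At each point either $a=1$ or $b=\delta$. As $q\geq2$, the sum of the first two terms is at least $2c_0$. The bracket is bounded uniformly for $1\leq H'\leq H$, and it does not depend on $L$.
\end{proof}

Next we define the maps. For each $i$ fix a smooth non-decreasing function $\chi_i:I_i\to[0,\pi]$ which equals $0$ near the left endpoint, equals $\pi$ near the right endpoint, and has positive derivative where $0<\chi_i<\pi$. Define $f_i:N\to\mathbb{S}^3\subset\mathbb{R}\times\mathbb{R}^3$ by
\begin{align*}
f_i(s,\omega,\eta)=\big(\cos\chi_i(s),\ \sin\chi_i(s)\,\omega\big)\qquad\text{on}\quad I_i\times\mathbb{S}^2\times\mathbb{S}^q.
\end{align*}
This region separates $N$, and we extend $f_i$ by the poles $(1,0)$ and $(-1,0)$ on its two sides. In the same way, using $I_j'$ and $\eta\in\mathbb{S}^q$ in place of $I_i$ and $\omega\in\mathbb{S}^2$, define $f_j':N\to\mathbb{S}^{q+1}$. At each point of $N$, all but at most one of these $2k$ maps take their value at a pole. Let
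\begin{align*}
f=\frac{1}{\sqrt{2k}}(f_1,\dots,f_k,f_1',\dots,f_k'),
\end{align*}
which is a smooth map to a unit sphere.

\begin{lem}\label{lem_smalltheta}
There are $H$ and $L\geq L(H)$ such that $\Theta(\hat{g}_{H,L},f)<\frac{1}{200k}$.
\end{lem}
\begin{proof}
Over $I_i$ the metric is the product $L^2ds^2+H^2g_{\mathbb{S}^2}+\delta^2g_{\mathbb{S}^q}$, and $f_i$ does not depend on $\eta$. Over $I_j'$ it is $L^2ds^2+g_{\mathbb{S}^2}+\delta^2H^2g_{\mathbb{S}^q}$, and $f_j'$ does not depend on $\omega$. Elsewhere these maps are locally constant. Hence $|\Delta_{\hat{g}_{H,L}}f|\leq C(L^{-2}+H^{-2})$, with $C$ independent of $H$ and $L$. By $(\ref{ineqn_Theta})$ and Lemma \ref{lem_psc}, it suffices to take first $H$ and then $L$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\hat{g}_1=\hat{g}_{H,L}$ be the metric of Lemma \ref{lem_smalltheta}. Let $\mathcal{U}$ be a $C^2$ neighborhood of $\hat{g}_1$ in which the scalar curvature is positive and $\Theta(\,\cdot\,,f)<\frac{1}{200k}$. Suppose that $(M,g)$ is a filling of $(N,[\hat{g}])$, with $\hat{g}\in\mathcal{U}$.

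We first extend the $2k$ maps simultaneously. Let $F$ be the extension of $f$ from Section \ref{section3}, and write $\sqrt{2k}\,F=(F_1,\dots,F_k,F_1',\dots,F_k')$. By Lemma \ref{lem_variance}, for each $p\in\overline{M}$ there is a single point $y\in N$ such that
\begin{align*}
|F_i(p)-f_i(y)|<\frac{1}{10},\qquad|F_j'(p)-f_j'(y)|<\frac1{10}\qquad\text{for all }i,j.
\end{align*}
In particular $F_i$ and $F_j'$ have no zeros. Dividing each of them by its norm changes it by less than $\frac1{10}$. After a further small approximation we obtain smooth maps
\begin{align*}
G_i:\overline{M}\to\mathbb{S}^3,\qquad G_j':\overline{M}\to\mathbb{S}^{q+1},
\end{align*}
which extend $f_i$ and $f_j'$. At each point of $\overline{M}$, all but at most one of them take their value within distance $\frac14$ of a pole.

Choose regular values $y_i$ of $G_i$ and $y_j'$ of $G_j'$ whose first coordinates have absolute value less than $\frac12$. Then the compact submanifolds
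\begin{align*}
W_i=G_i^{-1}(y_i),\qquad W_j'=(G_j')^{-1}(y_j')
\end{align*}
are pairwise disjoint. They have dimensions $q+1$ and $3$ respectively. Their boundaries are the spheres
\begin{align*}
S_i=\{s_i\}\times\{\omega_i\}\times\mathbb{S}^q,\qquad S_j'=\{s_j'\}\times\mathbb{S}^2\times\{\eta_j\},
\end{align*}
for some $s_i\in I_i$, $s_j'\in I_j'$, $\omega_i\in\mathbb{S}^2$ and $\eta_j\in\mathbb{S}^q$.

The sphere $S_i$ bounds a disc $D_i\subset\{\omega_i\}\times D^{q+1}$ in the tube. By $(\ref{eqn_order})$, $D_i$ meets $S_j'$ transversally in one point if $j\leq i$, and it is disjoint from $S_j'$ if $j>i$. The sphere $S_j'$ lies in a coordinate ball, so it bounds a singular $3$-chain $D_j'$ in $N$.

Attach a collar $N\times[0,3]$ to $\overline{M}$ along $N\times\{0\}$. The result is homeomorphic to $\overline{M}$, and its interior contains the cycles modulo $2$
\begin{align*}
&Z_i=W_i+S_i\times[0,1]+D_i\times\{1\},\\
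&Z_j'=W_j'+S_j'\times[0,2]+D_j'\times\{2\}.
\end{align*}
Their dimensions $q+1$ and $3$ add up to $n+1$. Since $W_i\cap W_j'=\emptyset$ and $S_i\cap S_j'=\emptyset$, the cycles $Z_i$ and $Z_j'$ meet only in $(D_i\cap S_j')\times\{1\}$, and there they meet transversally. So the intersection number $Z_i\cdot Z_j'$ modulo $2$ is $1$ for $j\leq i$ and $0$ for $j>i$. This matrix is invertible over $\mathbb{Z}_2$. Hence the classes of $Z_1',\dots,Z_k'$ are linearly independent in $H_3(M;\mathbb{Z}_2)$, which proves the first statement.

For a given $\overline{M}$ and a given component, choose $\hat{g}_0$ of positive scalar curvature with its class in that component, and take $k>\dim H_3(M;\mathbb{Z}_2)$. We may take $\mathcal{U}$ convex. The conformal classes of the smooth metrics in $\mathcal{U}$ then form an open subset of the component, and none of them can be filled on $M$. For the ball, take $\hat{g}_0$ to be the round metric and $k=1$.
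\end{proof}

\end{document}
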